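# Stability via sum rules: periodic and finite-gap KdV waves under localized perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cnoidal waves of the Korteweg–de Vries equation are nonlinearly stable under localized perturbations. The same holds for finite-gap solutions of every genus: a perturbation that is small in $H^n(\mathbb R)$, $n\ge0$, stays small for all time, up to a modulation of the phases. The constants also cover periodic perturbations of arbitrarily long period. We then prove a stability theorem for every smooth periodic solution, with infinitely many gaps allowed. The Lyapunov functional comes from a multi-cut sum rule whose boundary term is computed exactly.

## 1. Introduction

We study the KdV equation
$$u_t=-u_{xxx}+6uu_x \tag{1.1}$$
through sum rules for the operator $L_u=-\partial_x^2+u$. The classical example is the Faddeev–Zakharov identity for a decaying potential,
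$$\int u^2\,dx=\frac8\pi\int_{\mathbb R}\xi^2\log\frac1{|T(\xi)|}\,d\xi+\frac{16}3\sum_i|\lambda_i|^{3/2},$$
where $T$ is the transmission coefficient and the $\lambda_i$ are the eigenvalues. The right side is invariant under (1.1), and the left side is the squared distance to the zero solution. The identity is therefore a stability statement.

For a periodic wave the corresponding question is harder. Stability under perturbations of a fixed period has long been known. A localized perturbation, however, produces a solution that is neither periodic nor decaying. The conserved integrals diverge, and their renormalized versions do not control the perturbation, because distant parts of the wave drift out of phase. Rodrigues [R] proved stability up to phase modulation for the equation linearized at a cnoidal wave. To our knowledge, the nonlinear statement has remained open.

One motivation is the work of Gamboa, Nagel and Rouault [GNR25] on sum rules in the multi-cut regime, which builds on [GNR16, BSZ]. They take a potential $\mathcal V$ whose equilibrium measure lives on several arcs. The associated energy, built from $\operatorname{tr}\mathcal V$ of the operator, is a sum of local terms with no apparent sign. They show that it agrees with a large deviation rate function up to a bounded boundary term. They also show that no polynomial correction removes this term in general.

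We prove an identity of similar form for (1.1), using Riccati variables. Its energy can be read as the trace of a potential adapted to the spectrum of the wave, and is conserved by the Lax flow. A bounded error would be too large for a stability estimate, so we identify the boundary term: it is the integral of a closed one-form on the isospectral torus. Once it is subtracted, the energy density is a single square. The proofs are deterministic.

Several other ideas are borrowed. Working with one point in each gap goes back to Yuditskii [Y]. Riccati variables were used for the stability of solitons in [MV, BK], and conserved quantities built from the resolvent are central in [KV]. The algebra of Section 6.2 is related to Jacobi's integration of the Neumann system [Mu].

Section 2 fixes the notation and Section 3 recalls earlier results. The main theorems are stated in Section 4. Section 5 states the sum rule and derives the finite-gap theorems from it, and Section 6 contains the remaining proofs. Section 7 treats infinitely many gaps. The appendix shows that the modulation cannot be omitted.

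## 2. Notations and definitions

### 2.1 The isospectral torus

Let $g\ge1$ and $E=[E_0,\infty)\setminus\bigcup_{j=1}^gI_j$, where the gaps $I_j=(\alpha_j,\beta_j)$ have disjoint closures in $(E_0,\infty)$. Let $\Gamma$ be the compact Riemann surface
$$y^2=R(\lambda):=(E_0-\lambda)\prod_j(\lambda-\alpha_j)(\lambda-\beta_j).$$
Its real points form an oval $O_0$ through $\infty$ and an oval $O_j$ over each $\bar I_j$. The *Weyl sheet* is the copy of $\mathbb C\setminus E$ on which $y\sim-\sqrt{-\lambda}\,\lambda^g$ as $\lambda\to-\infty$.

The isospectral torus is $\mathcal T=O_1\times\dots\times O_g$. For $\theta=(\hat\mu_k)_k\in\mathcal T$, with $\hat\mu_k=(\mu_k,y_k)$, let $P=\prod_k(\lambda-\mu_k)$, and let $Q$ be the polynomial of degree less than $g$ with $Q(\mu_k)=y_k$. Put
$$N=\frac{R-Q^2}{P},\qquad M=\frac{Q+y}{P}=\frac N{y-Q},\qquad U(\theta)=E_0+\sum_k(\alpha_k+\beta_k-2\mu_k).$$
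Then $N$ is a polynomial, and $M$ is meromorphic on $\Gamma$ with simple poles exactly at the $\hat\mu_k$ and at $\infty$. We write $M^+$ for its value on the Weyl sheet and $M^-$ for its value on the other sheet.

We use the following classical facts [GH, Ch. 1]. There are analytic coordinates $\mathcal T\cong\mathbb R^g/\mathbb Z^g$ and vectors $\kappa,\nu\in\mathbb R^g$ such that the finite-gap solutions of (1.1) with spectrum $E$ are
$$q(t,x)=U(\theta_q),\qquad\theta_q=\theta_*+\kappa x+\nu t,\quad\theta_*\in\mathcal T .$$
For $g=1$ these are the cnoidal waves. With $D_\kappa$ the derivative along $\kappa$,
$$D_\kappa P=2Q,\qquad D_\kappa M=U-\lambda-M^2. \tag{2.1}$$
For $\lambda$ in a gap, $M^\pm(\theta_q,\lambda)$ is the logarithmic derivative of the solution of $L_q\psi=\lambda\psi$ that decays at $\pm\infty$.

### 2.2 Solutions and the modulated distance

Let $X$ be $\mathbb R$, or $\mathbb R/\ell\mathbb Z$ with $\ell\ge1$. Norms are taken on $X$ and are not normalized by $\ell$. Put $H^\infty=\bigcap_nH^n$.

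Let $q$ be a finite-gap or a smooth periodic solution. A *localized perturbation* of $q$ is a solution $u=q+p$ with $p\in C^\infty(\mathbb R;H^\infty(\mathbb R))$. Every $p(0)\in H^\infty$ generates a unique one. This is standard: one combines the energy method [BS] with Gronwall's lemma for the polynomial KdV integrals of $p$. See [P, L] for rougher data.

For an integer $n\ge0$, define
$$\mathfrak d_n(u)=\inf_{\theta:X\to\mathcal T}\big(\|u-U(\theta)\|_{H^n}+\|\theta'-\kappa\|_{H^n}\big).$$
This is a multiphase version of the space-modulated distance of [JNRZ]. On the line, $\mathfrak d_n(q+p)\le\|p\|_{H^n}$.

Equation (1.1) is the compatibility condition of the Lax system
$$L_u\psi=\lambda\psi,\qquad\psi_t=(2u+4\lambda)\psi_x-u_x\psi. \tag{2.2}$$
For $w=\psi_x/\psi\in\mathbb{RP}^1$ this system becomes
$$w_x=u-\lambda-w^2,\qquad w_t=-u_{xx}+2u_xw+(2u+4\lambda)w_x. \tag{2.3}$$
The right sides are smooth vector fields on $\mathbb{RP}^1$.

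## 3. The periodic and the linear theory

Stability under perturbations of the same period goes back to McKean [McK]; see also [ABS]. Deconinck and Kapitula [DK] treated cnoidal waves under perturbations whose period is a fixed multiple of that of the wave. Nivala and Deconinck [ND] treated periodic finite-gap solutions in the same setting. These results give no uniformity in the multiple.

For localized perturbations of cnoidal waves, spectral stability is proved in [BD] and linear modulated stability in [R]. Mikikits-Leitner and Teschl [MT] obtained long-time asymptotics for rapidly decaying perturbations of finite-gap solutions. Their formulas display the phase modulation, but they are not stability estimates in a Sobolev norm. Bukieda and de Rijk [BdR] proved nonlinear stability under localized perturbations for plane waves of the complex Klein–Gordon equation, where a gauge symmetry supplies the phase.

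## 4. Main results. Stability under localized perturbations

**Theorem 4.1.** *For every $E$ and $n\ge0$ there are $\delta,C>0$, depending only on $E$ and $n$, with the following property. Let $u$ be a localized perturbation of a finite-gap solution with spectrum $E$, or a smooth solution of any period $\ell\ge1$. If $\mathfrak d_n(u(0))\le\delta$, there is a smooth phase $\theta:\mathbb R\times X\to\mathcal T$ such that*
$$\sup_{t\in\mathbb R}\Big(\|u(t)-U(\theta(t))\|_{H^n}+\|\partial_x\theta(t)-\kappa\|_{H^n}\Big)\le C\,\mathfrak d_n(u(0)).$$

The case $g=1$ is the nonlinear stability of cnoidal waves.

**Corollary 4.2.** *Let $\phi$ be the profile of a cnoidal wave and let $n\ge0$. If $u(0)-\phi\in H^\infty(\mathbb R)$ is small in $H^n$, there is a smooth real function $\chi(t,x)$ such that, for all $t$,*
$$\|u(t)-\phi(\cdot+\chi(t,\cdot))\|_{H^n}+\|\partial_x\chi(t)\|_{H^n}\le C\|u(0)-\phi\|_{H^n}.$$

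Boundedness requires no smallness.

**Theorem 4.3.** *For every localized perturbation $u$ of a finite-gap solution and every $n$, we have $\sup_t\mathfrak d_n(u(t))<\infty$. In particular, $u$ and each of its derivatives are bounded on $\mathbb R^2$.*

For a general periodic solution the isospectral torus has infinite dimension, and we measure the distance to it locally.

**Theorem 4.4.** *Let $q$ be any smooth solution of period $1$, and let $\mathcal T$ be the set of $1$-periodic potentials isospectral to $q$. There are $\delta,C>0$ such that every localized perturbation $u=q+p$ with $\|p(0)\|_{L^1}\le\delta$ satisfies*
$$\sup_{t\in\mathbb R}\int_{\mathbb R}\inf_{\tilde q\in\mathcal T}\|u(t)-\tilde q\|^2_{L^2(x,x+1)}\,dx\le C\big(\|p(0)\|_{L^1}+\|p(0)\|_{L^2}\big)^2 .$$

Orbital stability with a constant phase is false.

**Proposition 4.5.** *Let $q$ be a finite-gap solution with $g\ge1$. For all $n$ and $\delta>0$ there is a localized perturbation with $\|p(0)\|_{H^n}\le\delta$ which, at some time, is at $L^2$ distance at least $1$ from every finite-gap potential with spectrum $E$.*

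## 5. The sum rule

### 5.1 Coordinates

Choose $c_j\in I_j$, and let $\hat c_j$ be the point over $c_j$ on the Weyl sheet. Put
$$\Pi(\lambda)=\prod_j(\lambda-c_j),\quad M_j=M(\theta,\hat c_j),\quad a_j=\frac{P(c_j)}{\Pi'(c_j)},\quad A_j=-\frac{8y(\hat c_j)}{\Pi'(c_j)} .$$
Define the constants $e_1,e_2$ by $R/\Pi^2=-\lambda+e_1+e_2\lambda^{-1}+O(\lambda^{-2})$.

**Lemma 5.1.** *The map $\theta\mapsto(M_1,\dots,M_g)$ is a diffeomorphism from $\mathcal T$ onto $(\mathbb{RP}^1)^g$.*

Let $u$ be any smooth potential, and let $\psi_j$ be nonzero real solutions of $L_u\psi_j=c_j\psi_j$. We define a phase $\theta(x)$ and a remainder $v(x)$ by
$$M_j(\theta)=w_j:=\psi_j'/\psi_j\quad(1\le j\le g),\qquad v=u-U(\theta). \tag{5.1}$$
Let $b$ be the smooth vector field on $\mathcal T$ that corresponds to $\sum_j\partial_{w_j}$ under Lemma 5.1. Comparing (2.1) with (2.3) gives
$$\theta'=\kappa+v\,b(\theta). \tag{5.2}$$
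Thus $v$ controls both terms of $\mathfrak d_n$.

### 5.2 The identity and the conservation laws

**Theorem 5.2 (Sum rule).** *The form*
$$\omega=\sum_j\Big(4a_j+\frac{A_jM_j}{1+M_j^2}\Big)dM_j$$
*is smooth and closed on $\mathcal T$. With $\Psi_j=(\psi_j,\psi_j')$, for all $x_1<x_2$,*
$$\int_{x_1}^{x_2}v^2\,dx=\int_{x_1}^{x_2}\big((u-e_1)^2+4e_2\big)dx+\sum_jA_j\log\frac{|\Psi_j(x_2)|}{|\Psi_j(x_1)|}-\int_{\theta|_{[x_1,x_2]}}\omega .$$

Here is the relation with [GNR25]. Take $u$ periodic, let the $\psi_j$ be decaying Floquet solutions, and integrate over a period. The logarithms become Lyapunov exponents, which are logarithmic potentials of the density of states. The first two terms on the right then form a regularized trace $\operatorname{tr}\mathcal V(L_u)$. The $A_j$ are proportional to the residues of $y/\Pi$, which is the Euler–Lagrange relation for an equilibrium density proportional to $|y/\Pi|$ on $E$. The left side is twice the large deviation action of (5.2) when $v$ is a small white noise. The last term is the boundary term.

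The next theorem expresses the invariance of this trace in local form, together with its higher-order versions.

**Theorem 5.3.** *Let $u$ be a smooth solution of (1.1), and let the $\psi_j$ solve (2.2). For each $m\ge0$,*
$$\partial_t\rho_m=\partial_x\mathcal J_m,$$
*where $\rho_m$ and $\mathcal J_m$ are smooth functions of $\theta$ and of finitely many $x$-derivatives of $u$. We have $\rho_0=v^2$, and $\rho_m=0$ when $v\equiv0$. If $v\in H^\infty(X)$, then $\rho_m$ is integrable and*
$$\Big|\int_X\rho_m-\|v^{(m)}\|_2^2\Big|\le\tfrac12\|v^{(m)}\|_2^2+K\|v\|_2^2. \tag{5.3}$$
*Here $K$ depends only on $E$, the $c_j$, $m$ and an upper bound for $\|v\|_2$.*

We also need to estimate $v$ in terms of the data.

**Proposition 5.4.** *(a) Let the $c_j$ be the midpoints of the gaps. If $\mathfrak d_n(u)$ is small, no $c_j$ is an eigenvalue of $L_u$ on $\mathbb R$. There is a solution $\psi_j$, unique up to a factor, that decays at $+\infty$. For this choice, $\|v\|_{H^n}\le C\mathfrak d_n(u)$. The constants do not depend on $X$.*

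*(b) Let $q$ be a finite-gap or smooth periodic potential, and let $p\in H^\infty(\mathbb R)$. Let $c$ lie in a gap of $q$ and not be an eigenvalue of $L_{q+p}$. Let $w$ and $w^q$ be the logarithmic derivatives of the solutions decaying at $+\infty$ for $q+p$ and for $q$. Then their distance in $\mathbb{RP}^1$ belongs to $L^2(\mathbb R)$ and tends to $0$ at $\pm\infty$.*

### 5.3 From the sum rule to stability

**Proof of Theorems 4.1 and 4.3.** For Theorem 4.1, take the $c_j$ to be the midpoints. For Theorem 4.3, take any $c_j\in I_j$ outside the countable set of eigenvalues of $L_{u(0)}$. Choose $\psi_j(0,\cdot)$ decaying at $+\infty$, evolve it by (2.2), and define $\theta,v$ by (5.1).

We claim that $\int_X\rho_m$ is conserved. On the circle, $w_j(0,\cdot)$ is periodic by uniqueness, and it stays periodic by (2.3). The claim follows from Theorem 5.3.

On the line, the time equation for $\Psi_j$ has bounded coefficients on each strip $|t|\le T$. Hence $|\Psi_j(t,x)|$ and $|\Psi_j(0,x)|$ are comparable, uniformly in $x$. So $\psi_j(t,\cdot)$ still decays at $+\infty$ and is not an eigenfunction. By Proposition 5.4(b), $\operatorname{dist}(\theta,\theta_q)$ lies in $L^2$ and tends to $0$ at $\pm\infty$, for each $t$. Differentiating $v=p+U(\theta_q)-U(\theta)$ repeatedly and using (5.2) gives $v(t)\in H^\infty$.

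The flux $\mathcal J_m$ is bounded on strips. Its difference from the flux of $q$ tends to $0$ as $x\to\pm\infty$. The flux of $q$ does not depend on $x$, because $\rho_m=0$ for $q$. Integrating the conservation law over $[0,t]\times[-x,x]$ and letting $x\to\infty$ proves the claim.

In particular $\|v(t)\|_2$ is constant, and (5.3) gives $\|v(t)\|_{H^n}\le C\|v(0)\|_{H^n}$. By (5.2) and induction, the derivatives of $\theta$ of orders $1,\dots,n$ are bounded in terms of $\|v\|_{H^n}$. Hence
$$\|u-U(\theta)\|_{H^n}+\|\theta'-\kappa\|_{H^n}=\|v\|_{H^n}+\|v\,b(\theta)\|_{H^n}\le C\|v(0)\|_{H^n},$$
where $C$ depends only on $E$, the $c_j$, $n$ and an upper bound for $\|v(0)\|_{H^n}$. This proves Theorem 4.3. With Proposition 5.4(a), it proves Theorem 4.1. ∎

## 6. Proofs

### 6.1 Proof of Lemma 5.1

The vector $(1,M)$ spans the eigenspace of $\begin{pmatrix}-Q&P\\N&Q\end{pmatrix}$ for the eigenvalue $y$. This traceless matrix never vanishes, since its determinant $-R$ has simple zeros. So the eigenspace is a line, and $M$ is a jointly analytic map from $\mathcal T\times(\Gamma\setminus\{\infty\})$ to the projective line.

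Let $F=\dot M$ be the derivative of $M$ along a tangent vector $\dot\theta$:
$$F=\frac{\dot Q}{P}-\frac{(Q+y)\dot P}{P^2}.$$
If $F\equiv0$, then $\dot P=\dot Q=0$, and so $\dot\theta=0$. Otherwise $F$ is a real meromorphic function on $\Gamma$. It vanishes at $\infty$, and its only poles are at the $\hat\mu_k$, of order at most two. Hence
$$Z=(F)+2\sum_k\hat\mu_k$$
is an effective divisor of degree $2g$ that contains $\infty$. Its degree on each oval is even, since $F$ changes sign an even number of times there.

If the derivative of $M_j\in\mathbb{RP}^1$ along $\dot\theta$ vanishes, then $\hat c_j\in Z$. (When $M_j=\infty$, that derivative is $-F/M^2$ evaluated at $\hat c_j$.) If this happened for every $j$, the degree of $Z$ would be at least $2g+1$, which is impossible.

So the map is a local diffeomorphism of compact connected manifolds, hence a covering. The only preimage of $(\infty,\dots,\infty)$ is $(\hat c_1,\dots,\hat c_g)$, so the covering has one sheet. ∎

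### 6.2 Proof of Theorem 5.2

Let $d$ be the exterior derivative on $\mathcal T$ at fixed $(\lambda,y)$. Then
$$B(\lambda):=dP\wedge dM=\frac{dP\wedge dQ}{P}.$$
At $\lambda=\mu_k$ we have $dP=-\partial_\lambda P\,d\mu_k$ and $dQ=dy_k-\partial_\lambda Q\,d\mu_k$. Both are multiples of a single one-form on $O_k$, so the numerator vanishes there. Since the numerator has degree at most $2g-2$,
$$B\text{ is a polynomial in }\lambda\text{ of degree at most }g-2. \tag{6.1}$$

For a polynomial $F$, the sum $\sum_jF(c_j)/\Pi'(c_j)$ is the coefficient of $\lambda^{-1}$ in $F/\Pi$ at infinity. Therefore $d\omega=4\sum_jB(c_j)/\Pi'(c_j)=0$.

The two expressions for $M$ give $PM^2-2yM=-N$. Thus $4a_jM_j^2+A_jM_j=-4N(c_j)/\Pi'(c_j)$ is smooth. Writing $dM_j=-M_j^2\,d(1/M_j)$ shows that $\omega$ is smooth across $M_j=\infty$.

By (2.3) and (5.1), at the point $\hat c_j$ we have
$$Pw_j'+2yw_j=(u-c_j)P+N.$$
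We divide by $\Pi'(c_j)$ and sum over $j$. Write $P/\Pi=1+a\lambda^{-1}+\tilde a\lambda^{-2}+\cdots$, where $2a=2\sum_k(c_k-\mu_k)=U-e_1$. Also,
$$N/\Pi=(R/\Pi^2)(\Pi/P)+O(\lambda^{-2}).$$
The coefficient of $\lambda^{-1}$ is $ua-\tilde a$ in $(u-\lambda)P/\Pi$, and $e_2-e_1a-a^2+\tilde a$ in $N/\Pi$. Their sum is $\frac14(u-e_1)^2-\frac14v^2+e_2$. Hence
$$v^2=(u-e_1)^2+4e_2+\sum_j\big(A_jw_j-4a_jw_j'\big). \tag{6.2}$$
Substitute $w_j=(\log|\Psi_j|)'-w_jw_j'/(1+w_j^2)$. The resulting identity extends across the zeros of the $\psi_j$ by continuity, and integration gives the theorem. ∎

### 6.3 Proof of Theorem 5.3

**A family of one-forms.** Fix $(\lambda,y)\in\Gamma$ and a solution $w$ of (2.3), and put $h=w-M(\theta)$. Then
$$Pw-y=Q+Ph,\qquad Pw^2-2yw=-N+2Qh+Ph^2 .$$
The form $\Xi=w\,dx+((2u+4\lambda)w-u_x)\,dt$ is closed by (2.3). On the $(t,x)$ plane, define
$$\Omega=2y\,\Xi+P\,dw+h\,dP .$$
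Then $d\Omega=dP\wedge dM$ is the pullback of $B(\lambda)$. Using $P_x=2Q+vD_bP$, we find the components
$$\Omega^x=(u-\lambda)P+N-Ph^2+vhD_bP,$$
$$\Omega^t=-Pu_{xx}+2(Q+Ph)u_x+(2u+4\lambda)\big((u-\lambda)P+N-2Qh-Ph^2\big)+hP_t. \tag{6.3}$$
By (2.3) and Lemma 5.1, $\theta_t$ is a smooth function of $\theta,u,u_x,u_{xx}$. The same is then true of $P_t$.

We use this construction in two cases. First, at $\hat c_j$ with $w=w_j$, we have $h=0$. This gives a form $\Omega_j$ that is smooth on the whole plane.

Second, we work at $\infty$, with $\lambda=-\zeta^2$ and the formal series $w=-\zeta+\sum_{k\ge1}s_k\zeta^{-k}$, where
$$s_1=-\frac u2,\qquad s_{k+1}=\frac12\Big(s_k'+\sum_{i=1}^{k-1}s_is_{k-i}\Big).$$
This series solves the first equation in (2.3). It also solves the second, because by (1.1) the defect is annihilated by $\partial_x+2w$, which is injective on formal series. Expanding $y$ and $M$ on the Weyl sheet, we obtain a formal series of forms $\Omega_\infty$.

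**The conserved densities.** By (6.1) and Lagrange interpolation, the form
$$\frac{\Omega_\infty}{\Pi(\lambda)}-\sum_j\frac{\Omega_j}{\Pi'(c_j)(\lambda-c_j)}$$
is closed. Its $dx$ component is a polynomial in $\lambda$ minus
$$\rho(\zeta)=\frac{Ph^2-vhD_bP}{\Pi}.$$
Let $\rho_m$ be $(-1)^m4^{m+1}$ times the coefficient of $\zeta^{-2m-2}$ in $\rho(\zeta)$. It satisfies a conservation law of the stated form.

**The estimate.** Give $v^{(i)}$ weight $i+1$, and give smooth functions of $\theta$ weight $0$. By (5.2), differentiation raises the weight by at most one.

By (2.1), the expansion of $M$ is the series $w$ computed with $v\equiv0$. So $h=\sum_{k\ge1}h_k\zeta^{-k}$, where $h_k$ is a polynomial in $v,v',\dots$ of weight at most $k$, with no constant term. Its linear term of weight $k$ is $-2^{-k}v^{(k-1)}$.

Moreover $P/\Pi=1+O(\zeta^{-2})$ and $D_bP/\Pi=O(\zeta^{-2})$. Hence $\rho_0=v^2$, and for $m\ge1$,
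$$\rho_m=(-1)^m\sum_{i=0}^{2m}v^{(i)}v^{(2m-i)}+\text{remainder}.$$
The first term integrates to $\|v^{(m)}\|_2^2$. The remainder consists of quadratic monomials of weight at most $2m+1$, and of monomials of degree at least three and weight at most $2m+2$. Their coefficients are smooth functions of $\theta$.

Integration by parts preserves this class and lets us assume that no factor carries more than $m$ derivatives. Take a monomial of degree $r$ with $D$ derivatives in total. Estimate its two highest factors in $L^2$ and the others in $L^\infty$. The Gagliardo–Nirenberg inequalities, which are uniform in $\ell\ge1$, bound its integral by
$$C\|v\|_2^{r-s}\|v\|_{H^m}^{s},\qquad s=\frac{D+r/2-1}{m}<2 .$$
Young's inequality now gives (5.3), since $2(r-s)/(2-s)\ge2$. ∎

### 6.4 Proof of Proposition 5.4

We use a form of the roughness of exponential dichotomies [Co].

**Lemma 6.1.** *Consider $Y'=(\operatorname{diag}(d_+,d_-)+W)Y$ on $\mathbb R$, where for some $\varsigma>0$*
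$$\pm\int_x^{x'}d_\pm\le K-\varsigma(x'-x)\qquad(x\le x'). \tag{6.4}$$
*Put $\varepsilon(x)=\int e^{-\varsigma|z|}|W(x+z)|\,dz$. If $\sup\varepsilon$ is small in terms of $K$, there are independent solutions $Y^\pm$ that decay exponentially at $\pm\infty$ and grow exponentially at $\mp\infty$. Moreover $|Y_2^+/Y_1^+|\le C_K\,\varepsilon$.*

**Proof.** The slope $\xi=Y_2/Y_1$ of a solution is obtained from
$$\xi(x)=-\int_x^\infty e^{\int_x^{x'}(d_+-d_-)}\big(W_{21}+(W_{22}-W_{11})\xi-W_{12}\xi^2\big)(x')\,dx'.$$
The right side is a contraction on $\{\|\xi\|_\infty\le1\}$, and the fixed point satisfies $|\xi|\le C_K\varepsilon$. Then $Y_1'/Y_1=d_++O(|W|)$, while $\int_x^{x'}|W|\le C\sup\varepsilon\cdot(1+\varsigma(x'-x))$. This gives $Y^+$. The construction of $Y^-$ is symmetric. ∎

**Proof of (a).** Fix $j$. On the universal cover of $\mathcal T$, take smooth unit vectors $f_\pm(\theta)$ spanning the lines $(1,M^\pm(\theta,c_j))$. They are uniformly transversal. For a finite-gap potential, the solutions along these lines are $\exp(\int d_\pm)f_\pm$, where the $d_\pm$ are smooth functions on $\mathcal T$.

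Along every orbit of $\kappa$, $\int_0^xd_+\to-\infty$ as $x\to+\infty$. By compactness, this integral reaches $-1$ within a uniformly bounded length. Concatenation gives (6.4) for $d_+$, with uniform constants. The constancy of the Wronskian gives it for $d_-$.

Let $u=U(\theta_0)+r$, with $\delta=\|r\|_{H^n}+\|\theta_0'-\kappa\|_{H^n}$ small. On each interval of a fixed large length, $\theta_0$ is within $C\delta$ of an orbit of $\kappa$. So (6.4) persists along $\theta_0$, with other uniform constants.

In the frame $f_\pm(\theta_0(x))$, the equation $L_u\psi=c_j\psi$ has the form of Lemma 6.1 with $|W|\le C(|r|+|\theta_0'-\kappa|)$. This gives the assertions on $\psi_j$. By Lemma 5.1 it also gives
$$\|\chi\|_{L^\infty}+\|\chi\|_{L^2(X)}\le C\delta,\qquad\chi=\theta-\theta_0 .$$
Finally,
$$v=r+U(\theta_0)-U(\theta_0+\chi),\qquad\chi'=v\,b(\theta_0+\chi)-(\theta_0'-\kappa).$$
For $k\le n$, the bound $\|\chi\|_{H^k}\le C\delta$ gives $\|v\|_{H^k}\le C\delta$, and then $\|\chi\|_{H^{k+1}}\le C\delta$. By induction $\|v\|_{H^n}\le C\delta$. Since $v$ does not depend on $\theta_0$, we may take the infimum.

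**Proof of (b).** The same frame is available along $q$; in the periodic case it comes from Floquet theory. Let $\tilde p$ equal $p$ outside a large interval and $0$ inside it. Lemma 6.1 applies to $q+\tilde p$, with $\varepsilon\in L^2$ and $\varepsilon\to0$ at $\pm\infty$. It yields solutions $\tilde\psi^\pm$.

On the right half-line, the decaying solution for $q+p$ is $\tilde\psi^+$. On the left half-line it is a combination of $\tilde\psi^+$ and $\tilde\psi^-$. The coefficient of $\tilde\psi^+$ is nonzero, because $c$ is not an eigenvalue. So its direction approaches that of $\tilde\psi^+$ exponentially at $-\infty$. ∎

## 7. Infinitely many gaps

We prove Theorem 4.4 by applying the sum rule with the first $g$ gaps and letting $g\to\infty$. If $q$ has finitely many open gaps, the same proof applies with no limit. If it has none, $q$ is constant and $\|p\|_2$ is conserved.

### 7.1 Uniform estimates

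By Galilean invariance, assume $E_0=0$. Let $I_j$ be the open gaps, with lengths $\gamma_j$ and midpoints $c_j$, and put $k_j=\sqrt{c_j}$. We use the classical description of a smooth periodic potential [McT, Cr]:

- The components of the spectrum have length at least some $\eta>0$, and $\sum_jc_j^2\sqrt{\gamma_j}<\infty$.
- The set $\mathcal T$ is the product of the ovals, with coordinates $(\mu_k,\sigma_k)$. Here $\sigma_k=+$ on the Weyl sheet and $\sigma_k=-$ on the other.
- The trace formula for $U$ holds, and so do the following formulas, with $y$ on the Weyl sheet:

$$\frac yP=-\sqrt{-\lambda}\prod_k\frac{\sqrt{(\lambda-\alpha_k)(\lambda-\beta_k)}}{\lambda-\mu_k},\qquad M^\pm=\pm\frac yP+\sum_k\frac{\sigma_kH_k(\mu_k)}{\lambda-\mu_k}, \tag{7.1}$$
where $H_k=(\lambda-\mu_k)y/P$. Keeping only $k\le g$ gives the objects of Section 2 for the first $g$ gaps. Constants below do not depend on $g\le\infty$, $j$ or $\theta$.

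On $I_j$ we have $H_j=\pm K_j\sqrt{(\lambda-\alpha_j)(\beta_j-\lambda)}$, with $K_j\asymp k_j$ and $|K_j'|\le Ck_j$. Consequently
$$M_j^\pm:=M^\pm(c_j)=\frac{\pm H_j(c_j)+\sigma_jH_j(\mu_j)}{c_j-\mu_j}+O(1).$$
With $\tau_j=|c_j-\mu_j|/\gamma_j$, this gives
$$|M_j^{\sigma_j}|\le\frac{Ck_j}{\tau_j},\qquad|M_j^{-\sigma_j}|\le Ck_j,\qquad|M_j^+-M_j^-|\asymp\frac{k_j}{\tau_j},\qquad|a_j|\asymp\gamma_j\tau_j. \tag{7.2}$$
The last estimate follows from $a_j=(c_j-\mu_j)\prod_{k\ne j}(c_j-\mu_k)/(c_j-c_k)$.

The same formulas show that, as $g\to\infty$, each of
$$U,\qquad M_j^\pm\in\mathbb{RP}^1,\qquad a_j,\qquad a_j(M_j^++M_j^-),\qquad a_jM_j^+M_j^-$$
converges uniformly in $\theta$ to a continuous function on $\mathcal T$. Define $\varphi_j\in\mathbb R/\pi\mathbb Z$ by $M_j^+=k_j\tan\varphi_j$.

**Lemma 7.1.** *For $g<\infty$, in the coordinates $(\varphi_1,\dots,\varphi_g)$, we have $|\partial U/\partial\varphi_j|\le C\gamma_j$.*

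**Proof.** Let $G$ be the Green function of the complement of the $g$-gap set. We first show that
$$G(\lambda,z)\le C\gamma_k\quad\text{for }z\in\bar I_k,\ \lambda\in\mathbb R,\ \operatorname{dist}(\lambda,I_k)\ge\eta,\qquad\text{and}\qquad e^{G(c_j,\mu_j)}\asymp\tau_j^{-1}. \tag{7.3}$$
For the first bound, enlarge the domain to the complement of $[\alpha_k-\eta/2,\alpha_k]\cup[\beta_k,\beta_k+\eta/2]$. Its Green function with pole at $\infty$ is at most $\frac12\log(1+2\gamma_k/\eta)$ on $I_k$. Harnack's inequality then replaces $\infty$ by $\lambda$. For the second bound, compare the domain with the disc of diameter $I_j$, and with the complement of $[\beta_j,\beta_j+\gamma_j/C]$.

By continuity we may assume $\mu_k\ne c_k$ for all $k$. Put $F=\partial M/\partial\varphi_j$ and $\dot U=\partial U/\partial\varphi_j$, and assume $\dot U\ne0$. At infinity, $F\sim-\dot U/(2\zeta)$.

The divisor $Z$ of Section 6.1 has degree at least two on $O_0$ and on each $O_k$ with $k\ne j$. This exhausts its degree. So it consists of $\infty$, one point over some $z_0\le0$, and two points over $c_k,c_k'\in\bar I_k$ for each $k\ne j$. Writing $F^\pm$ for the values on the two sheets,
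$$F^+F^-=\frac{\dot U^2}{4}\,\frac{(\lambda-z_0)\prod_{k\ne j}(\lambda-c_k)(\lambda-c_k')}{P^2}.$$
Hence $|F^+F^-|(c_j)\ge C^{-1}\dot U^2k_j^2/(\gamma_j\tau_j)^2$.

The ratio $F^+/F^-$ has modulus one on the spectrum and at infinity. Thus $\log|F^+/F^-|$ is the signed sum of the Green functions at its poles and zeros. By (7.3), its value at $c_j$ is $2\sigma_jG(c_j,\mu_j)+O(1)$. Therefore
$$|F^+(c_j)|\ge C^{-1}|\dot U|\,\frac{k_j}{\gamma_j}\times\begin{cases}\tau_j^{-2}&\text{if }\sigma_j=+,\\1&\text{if }\sigma_j=-.\end{cases}$$
On the other hand, $F^+(c_j)=k_j\big(1+(M_j^+/k_j)^2\big)$. By (7.2) this is at most $Ck_j\tau_j^{-2}$ in the first case and $Ck_j$ in the second. ∎

Letting $g\to\infty$, we obtain on $\mathcal T$
$$|U(\theta)-U(\tilde\theta)|\le C\sum_j\gamma_j\,|\varphi_j(\theta)-\varphi_j(\tilde\theta)|. \tag{7.4}$$
The map $\theta\mapsto(\varphi_j)_{j\ge1}$ is continuous. It is onto, by Lemma 5.1, uniform convergence and compactness.

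### 7.2 Proof of Theorem 4.4

**The remainder controls the distance.** Given $u$ and solutions $\psi_j$ at the points $c_j$, write $w_j=k_j\tan\varphi_j$. Then
$$\varphi_j'=-k_j+k_j^{-1}u\cos^2\varphi_j .$$
Choose $\theta(x)$ with these coordinates, and put $v=u-U(\theta)$. By (7.4), $v$ does not depend on the choice.

Fix $x_0$, and let $\tilde q\in\mathcal T$ have angles $\tilde\varphi_j$ equal to the $\varphi_j$ at $x_0$. Put $S=\sum_j\gamma_j|\varphi_j-\tilde\varphi_j|$. Then
$$|u-\tilde q|\le|v|+CS,\qquad S(x)\le C\int_{x_0}^x\big(|u-\tilde q|+S\big).$$
Gronwall's lemma yields
$$\|u-\tilde q\|_{L^2(x_0,x_0+1)}\le C\|v\|_{L^2(x_0,x_0+1)}. \tag{7.5}$$
Applied to $u\in\mathcal T$, this shows that $\theta\mapsto(\varphi_j)$ is injective, hence a homeomorphism. It remains to bound $\|v(t)\|_2$.

**The initial estimate.** Work in the variables $(\psi,\psi'/k_j)$, with the frame of unit vectors along the two Floquet solutions of $q(0)$ at $c_j$. By (7.2), this frame is uniformly transversal. The functions $d_\pm$ are uniformly bounded and periodic, with means $\mp\Lambda(c_j)$, where $\Lambda$ is the Lyapunov exponent.

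In the gaps $|\Lambda'|=|P/2y|$, where the $\mu_k$ are taken to be the critical points of the discriminant. Also $\Lambda$ vanishes at the ends of each gap. Integrating over the half of $I_j$ that avoids the critical point gives $\Lambda(c_j)\ge\gamma_j/(Ck_j)$.

So (6.4) holds with a uniform $K$ and with $\varsigma=\gamma_j/(Ck_j)$, while $|W|\le C|p(0)|/k_j$. If $\|p(0)\|_1$ is small, Lemma 6.1 applies for all $j$ at once. No $c_j$ is an eigenvalue, and for the solutions decaying at $+\infty$, Young's inequality gives
$$\|\varphi_j-\varphi_j^q\|_2\le C\|p(0)\|_1\,(k_j\gamma_j)^{-1/2}.$$
By (7.4) and $\sum_j\sqrt{\gamma_j}<\infty$,
$$\|v(0)\|_2\le\|p(0)\|_2+C\|p(0)\|_1. \tag{7.6}$$

**Conservation.** Evolve the $\psi_j$ by (2.2). Let $\theta^g,v^g$ be defined by (5.1) with the first $g$ gaps; here $e_1=0$. The form $\sum_{j\le g}\Omega_j/\Pi'(c_j)$ is closed by (6.1). So (6.2) and (6.3) give $\partial_t(v^g)^2=\partial_x\mathcal J^g$, where
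$$\mathcal J^g=u_x^2-2uu_{xx}+4u^3-4\sum_{j\le g}a_j\Big(-u_{xx}+(M_j^++M_j^-)u_x+(2u+4c_j)(u-c_j-M_j^+M_j^-)\Big).$$
By (7.2), the $j$th term is $O(c_j^2\gamma_j)$ on each time strip.

Every limit point of $\theta^g(t,x)$ has coordinates $\varphi_j(t,x)$, so $\theta^g\to\theta$ pointwise. By dominated convergence, the conservation law integrated over a rectangle passes to the limit. The limiting flux $\mathcal J$ is a continuous function of $(\theta,u,u_x,u_{xx})$.

We now argue as in Section 5.3. For each $j$ and $t$, Proposition 5.4(b) gives $\varphi_j-\varphi_j^q\to0$ as $x\to\pm\infty$. Hence the fluxes of $u$ and $q$ differ by $o(1)$ at infinity. The time integral of the flux of $q$ does not depend on $x$, because $v=0$ for $q$. Thus $\|v(t)\|_2=\|v(0)\|_2$.

Square (7.5), integrate over $x_0$, and use (7.6). ∎

## Appendix. Proof of Proposition 4.5

By Galilean invariance, $z=1+6tq_x$ solves the linearization of (1.1) at $q$. Fix a nonzero $\chi\in C_c^\infty(\mathbb R)$ and put
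$$f=\delta'\ell^{-1/2}\chi(x/\ell)\,z .$$
Choose $\delta'>0$ so that $\|f(0)\|_{H^n}\le\delta$ for all $\ell\ge1$. For fixed $T$, the function $q+f$ solves (1.1) on $[0,T]$ up to an error that is $O(\ell^{-1/2})$ in $L^2$.

Let $u$ be the solution with the same initial value, and put $r=u-q-f$. Then
$$\frac d{dt}\|r\|_2\le3\|(q+f)_x\|_\infty\|r\|_2+O(\ell^{-1/2}),$$
so $\|r(T)\|_2\to0$ as $\ell\to\infty$.

No potential with spectrum $E$ is constant. By compactness, the mean of $q_x^2$ is therefore bounded below on $\mathcal T$. Hence
$$\liminf_{\ell\to\infty}\|u(T)-q(T)\|_2\ge\delta'T/C,$$
which exceeds $1$ for large $T$. Any other finite-gap potential differs from $q(T)$ by a nonzero quasi-periodic function, so it is at infinite $L^2$ distance from $u(T)$. ∎
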